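\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\TT}{\widehat{T}}

\begin{document}

\title{A better-than-2 approximation algorithm for\\ the single-sink rent-or-buy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomized 1.99-approximation algorithm for the single-sink rent-or-buy problem. The best earlier ratio was 2.80, from the sampling algorithm of Eisenbrand, Grandoni, Rothvo\ss{} and Sch\"afer, and the known hardness bound is 1.278.

The algorithm carries to network design the scheme that Byrka and Aardal used for uncapacitated facility location: a client first tries the facilities offered to it by a fractional solution, and pays for a longer route through a cluster center only if this fails. We round the assignment of clients and the Steiner tree together, so that edges bought for connectivity also serve clients. In combination with bifactor algorithms for facility location, the method also lowers the ratio for connected facility location from 3.19 to 2.45, and to 2.40 for unit demands.
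\end{abstract}
{\bf Key words.} Rent-or-buy, connected facility location, approximation algorithms, LP-rounding.

\section{Introduction}

\subsection{Background on rent-or-buy and connected facility location}

An instance of \emph{Connected Facility Location} (ConFL) consists of a finite metric space $(V,d)$, a set $\F\subseteq V$ of \emph{facilities} with opening costs $f_i\ge0$, a set $\C$ of \emph{clients} with demands $w_j>0$, each located at a point of $V$, and a number $M>0$. A solution opens a nonempty set $O\subseteq\F$ and buys a tree that contains $O$. Its cost is
\[
 \sum_{i\in O}f_i\;+\;M\cdot(\mbox{length of the tree})\;+\;\sum_{j\in\C}w_j\,d(j,O).
\]
We write $F^*$, $S^*$ and $C^*$ for these three terms in an optimal solution.

In the \emph{Single-Sink Rent-or-Buy} problem (SROB), every point is a facility of cost zero, and a given \emph{root} $o$ must be open. The name comes from an equivalent formulation. Each client sends its demand to $o$, and an edge is either bought, at $M$ times its length, or rented, at its length per unit of flow. SROB contains the Steiner tree problem, and ConFL also contains Uncapacitated Facility Location (UFL), where no tree is required.

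Constant ratios were first obtained by Karger and Minkoff~\cite{KM} and by Gupta et al.~\cite{GKKRY}. The primal-dual algorithms of Swamy and Kumar~\cite{SK} achieve 4.55 for SROB and 8.55 for ConFL. Gupta, Kumar and Roughgarden~\cite{GKR} reached 3.55 for SROB by random sampling. Eisenbrand, Grandoni, Rothvo\ss{} and Sch\"afer~\cite{EGRS} improved the two ratios to 2.92 and 4. With the $(\ln4+\epsilon)$-approximation for Steiner tree of Byrka, Grandoni, Rothvo\ss{} and Sanit\`a~\cite{BGRS}, the former becomes 2.80. Grandoni and Rothvo\ss~\cite{GR} then gave a 3.19-approximation for ConFL. To our knowledge, neither 2.80 nor 3.19 has been improved since. The known hardness bounds are 1.278 for SROB~\cite{GR} and 1.463 for ConFL, the latter inherited from UFL~\cite{GK}.

\subsection{Some earlier techniques}

Byrka and Aardal~\cite{BA}, building on Chudak and Shmoys~\cite{CS}, round a fractional UFL solution after multiplying its openings by a parameter $\gamma$. A client finds one of its own facilities open except with probability $e^{-\gamma}$, and only in the remaining case does it travel through a cluster center. The cost of this fallback route is therefore discounted, and $\gamma$ balances the factors on the different parts of the optimum. This is the idea we transfer.

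The sampling algorithms for SROB~\cite{GKR,EGRS} have only a fallback route. They sample demand at rate $\alpha/M$, buy a Steiner tree on the sample, and send every client to the nearest sampled point. By \emph{core detouring} with \emph{flow canceling}, Eisenbrand et al.\ bound the cost by essentially
\begin{equation}\label{eq:old}
 (\rho_{st}+0.807/\alpha)\,S^*+(2+\rho_{st}\,\alpha)\,C^*,
\end{equation}
where $\rho_{st}$ is the Steiner tree ratio. The resulting guarantee stays above 2.5 even with exact Steiner trees.

The Steiner tree algorithm of~\cite{BGRS} repeatedly solves an LP over small components, draws one component, and contracts it. Its analysis uses \emph{witness edges} to measure for how long each edge of an optimal tree is still needed.

\subsection{Our contribution}

We show that SROB can be approximated within a factor smaller than 2, namely 1.99 (Theorem~\ref{thm:srob}). The proof is self-contained. For ConFL we obtain 2.45 using the UFL algorithm of Jain et al.~\cite{JMMSV}, and 2.40 for unit demands using a recent UFL algorithm~\cite{HMM} (Theorem~\ref{thm:confl}). The ratios hold in expectation, and the expected running times are polynomial.

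We add assignment variables to the LP of~\cite{BGRS}, so that components play the role of facilities. The main technical step is Lemma~\ref{lem:main}. It allows us to calculate as if the edges that are still needed were independent of the clients that are still waiting, although the algorithm may correlate them. For SROB the fallback terms of~(\ref{eq:old}) are then multiplied by less than $0.285$, while the factor on the tree grows only from $\ln4$ to $1.561$.

\paragraph{Sketch of the algorithm.}
\begin{enumerate}
\item Sample clients. Together with the root they form the \emph{terminals}, which act as cluster centers.
\item Give each client a fallback facility that is attached to a terminal.
\item Solve an LP that connects the terminals and assigns the waiting clients to components.
\item Buy one random component, contract its terminals, and settle some of the clients assigned to it.
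\item Repeat Steps 3 and 4 until the terminals are connected and no client waits.
\end{enumerate}

Section~\ref{sec:prelim} defines the LP and the rounding. Section~\ref{sec:bound} bounds the LP value during the rounding. Sections~\ref{sec:srob} and~\ref{sec:confl} apply this bound to the two problems, and Section~\ref{sec:concl} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions and sampling}

After dividing all demands and opening costs by $M$, we assume $M=1$. For ConFL we try every facility as the root $o$ and keep the best result. We may thus assume that $o$ is open in an optimal solution. Since both that solution and ours pay for $o$, we may also assume $f_o=0$.

An \emph{$\alpha$-sample} is a set $R\subseteq V$ that consists of $o$ and the locations of randomly chosen clients, where client $j$ is chosen independently with probability $1-e^{-\alpha w_j}$. The points of $R$ are the terminals. All our final inequalities have slack, so irrational parameters can be replaced by close rational ones.

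\subsection{Components and the relaxation}

Fix $R$, a constant $k\ge2$, and a \emph{fallback distance} $b_j\ge0$ for each client. A \emph{component} $Q$ consists of a set $R_Q\subseteq R$, a \emph{sink} $r_Q\in R_Q$, and a possibly empty set $F_Q\subseteq\F$, with $|R_Q|,|F_Q|\le k$. Its cost $c_Q$ is $f(F_Q)$ plus the length of a minimum Steiner tree on $R_Q\cup F_Q$. Put
\[
 c_{jQ}=w_j\min\{b_j,\,d(j,F_Q)\},\qquad\mbox{where } d(j,\emptyset)=\infty .
\]

A \emph{state} is a partition $\Pi$ of $R$ into classes together with a set $U\subseteq\C$ of \emph{waiting} clients. Let $\LP(\Pi,U)$ be the value of the following program, in which $Z$ ranges over the nonempty unions of classes that avoid $o$.
\begin{align}
 \min\quad&\sum_Qc_Qx_Q+\sum_{j\in U}\sum_Qc_{jQ}z_{jQ}\notag\\
 \mbox{s.t.}\quad&\sum_{Q:\;R_Q\cap Z\ne\emptyset,\ r_Q\notin Z}x_Q\ge1&&\mbox{for all }Z,\label{eq:cut}\\
 &\sum_Qz_{jQ}=1&&\mbox{for all }j\in U,\notag\\
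 &0\le x_Q\le1,\quad 0\le z_{jQ}\le x_Q&&\mbox{for all }Q\mbox{ and }j\in U.\notag
\end{align}
The program is feasible, there are polynomially many components, and each $c_Q$ is computable in polynomial time. As in~\cite{BGRS}, constraints~(\ref{eq:cut}) are separated by minimum cuts. The network has an arc of infinite capacity to $Q$ from each class that meets $R_Q$, and an arc of capacity $x_Q$ from $Q$ to the class of $r_Q$. Hence the LP is solvable in polynomial time.

\subsection{Iterative rounding}

Procedure \textsc{Round} starts with singleton classes and $U=\C$. While $|\Pi|>1$ or $U\neq\emptyset$, it does the following.
\begin{enumerate}
\item Compute, by a fixed deterministic rule, an optimal solution $(x,z)$ for the current state.
\item Draw a component $Q$ with probability proportional to $x_Q$. Buy its tree, open $F_Q$, merge the classes that meet $R_Q$, and charge $c_Q$.
\item For each $j\in U$, independently with probability $z_{jQ}/x_Q$, remove $j$ from $U$ and charge $c_{jQ}$.
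\end{enumerate}
An iteration changes the state with probability at least $1/\sum_Qx_Q$, so the expected number of iterations is polynomial. At the end the bought edges connect $R$ and all opened facilities. If every client $j$ has a fallback facility within distance $b_j$, the total charge covers the bought components and all connection costs.

For the analysis we run the procedure in continuous time. In each state, component $Q$ is drawn at rate $x_Q$, with $x=0$ in the final state. This does not change the distribution of the sequence of iterations. Let $(\Pi_s,U_s)$ be the state at time $s$. Charges accrue at an expected rate equal to the LP value, so
\begin{equation}\label{eq:integral}
 \E[\mbox{total charge}]=\int_0^\infty\E[\LP(\Pi_s,U_s)]\,ds .
\end{equation}

\section{Bounding the relaxation over time}\label{sec:bound}

\subsection{Motivation and intuition}

Drawing from a fixed fractional solution until time $\gamma$ corresponds to scaling it by $\gamma$: we pay $\gamma$ times its cost, and a client is missed with probability $e^{-\gamma}$. Accordingly, until time $\gamma$ we bound the LP value by offering it essentially the whole optimal tree.

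Later we offer only the edges that are still needed to connect the terminals, together with branches that hang from them. With $p=e^{-s}$, an edge is needed at time $s$ with probability at most
\[
 \pi(p)=\frac{2p}{1+p},
\]
and a client waits with probability $p$. We would like to credit the edge with serving the client with probability $\pi(p)\,p$. The two events may be dependent, so this is not directly justified. Instead we bound the LP value by a \emph{submodular} function of the surviving witness edges and the waiting clients. For such a function independence turns out to be the worst case.

\subsection{Witness edges and waiting clients}

A set $A$ of edges on $R$ \emph{connects} $\Pi$ if it forms a connected graph on the classes of $\Pi$. The first lemma is the Bridge Lemma argument of~\cite{BGRS} in continuous time. We include the proof.

\begin{lemma}\label{lem:witness}
Let $W$ be the edge set of a connected multigraph on $R$, loops allowed. The process $(\Pi_s,U_s)$ can be extended to a finite Markov chain $(\Pi_s,U_s,A_s)$ in which $A_0=W$, the set $A_s$ only shrinks, $A_s$ always connects $\Pi_s$, and in every state each element of $A_s\cup U_s$ is removed at rate exactly 1.
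\end{lemma}

\begin{proof}
A waiting client is removed at rate $\sum_Qz_{jQ}=1$. In a state $(\Pi,U,A)$, fix a spanning tree $A'\subseteq A$ on the classes. Each edge of $A\setminus A'$ is removed by its own clock of rate 1. Call $\Delta\subseteq A'$ \emph{$Q$-removable} if $A'\setminus\Delta$ connects the partition obtained by drawing $Q$. We claim that for all weights $\omega\ge0$ on $A'$,
\begin{equation}\label{eq:bridge}
 \sum_Qx_Q\max\{\omega(\Delta):\Delta\mbox{ is $Q$-removable}\}\ \ge\ \omega(A').
\end{equation}

For $t\ge0$, suppose the edges of weight at most $t$ group the classes into $n_t$ parts, of which $n_t(Q)$ meet $R_Q$. Then $A'$ has $n_t-1$ edges heavier than $t$. After $Q$ is drawn, a minimum spanning tree within $A'$ has $n_t-n_t(Q)$ such edges. Its complement in $A'$ is $Q$-removable and has $n_t(Q)-1$ of them. Summing~(\ref{eq:cut}) over the parts that avoid $o$ gives $\sum_Qx_Q(n_t(Q)-1)\ge n_t-1$. Integration over $t$ proves~(\ref{eq:bridge}).

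Suppose that a random $Q$-removable set is deleted whenever $Q$ is drawn. The vectors of removal rates that can be obtained in this way form a down-closed polytope in $\mathbb R_{\ge0}^{A'}$. If it did not contain the all-ones vector, some $\omega\ge0$ would separate the two, contrary to~(\ref{eq:bridge}).
\end{proof}

Let $X[p]$ denote a random subset of $X$ that keeps each element independently with probability $p$. Recall that $h$ is submodular if $h(X\cup X')+h(X\cap X')\le h(X)+h(X')$. The next proof uses the multilinear extension, a standard tool in submodular optimization~\cite{CCPV}.

\begin{lemma}\label{lem:compare}
Let $X_s=A_s\cup U_s$. For every submodular function $h$ on the subsets of $X_0$, monotone or not, we have $\E[h(X_s)]\le\E[h(X_0[e^{-s}])]$.
\end{lemma}

\begin{proof}
The function $H(X,p)=\E[h(X[p])]$ is submodular in $X$. Put $m_e=H(X,p)-H(X\setminus\{e\},p)$ for $e\in X$. Multilinearity in the inclusion probabilities gives $\sum_{e\in X}m_e=p\,\partial_pH(X,p)$. Submodularity gives
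\[
 H(X\setminus\Delta,p)-H(X,p)\le-\sum_{e\in\Delta}m_e\qquad\mbox{for all }\Delta\subseteq X.
\]
Every element is removed at rate exactly 1. Hence, in any state, the transitions of the chain change $H(\cdot,p)$ at an expected rate of at most $-p\,\partial_pH(X,p)$. It follows that $t\mapsto\E[H(X_t,e^{t-s})]$ has a nonpositive derivative on $[0,s]$. Its values at $t=s$ and $t=0$ are the two sides of the inequality.
\end{proof}

\subsection{The reference tree}

The objects defined here are used only in the analysis. Let $\delta=10^{-4}$.

\paragraph{Removing light facilities.}
Walk from $o$ along an Euler tour of the doubled optimal tree. At the first visit to an open facility $i\ne o$, pick up its clients. If the demand being carried is now at least $\delta$, assign all of it to $i$, and otherwise close $i$. Assign what is left at the end to $o$. Let $\sigma$ be the new assignment and $d_j=d(j,\sigma(j))$. Every remaining facility other than $o$ has demand at least $\delta$. Less than $\delta$ is carried over any edge of the tour, so
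\begin{equation}\label{eq:C}
 C:=\sum_jw_jd_j\le C^*+2\delta S^*.
\end{equation}

By pruning, shortcutting and adding edges of length zero, turn the optimal tree into a rooted tree $T$ of length $S\le S^*$ with the following properties. Its nodes are located at points of $V$. The root is located at $o$ and has one child, and all other inner nodes have two children. The leaves are the remaining facilities, including $o$, and the path from the root to the leaf $o$ has length zero. We write $d_e$ for the length of an edge $e$ and $w_e$ for the demand assigned to the leaves below it.

\paragraph{Attaching the sample.}
Order the clients according to the left-to-right order of the leaves $\sigma(j)$, and give them consecutive intervals of lengths $w_j$ on the real line. Take a Poisson process of rate $\alpha$ on the whole line. Choosing the clients whose intervals contain a Poisson point produces an $\alpha$-sample $R$.

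For each Poisson point in the interval of $j$, attach below the leaf $\sigma(j)$ a \emph{leg} of length $d_j$ that ends in a new node located at $j$. Attach one more leg, of length zero, below the leaf $o$. Several legs at the same leaf are hung from a binary tree with edges of length zero. Call the resulting tree $\TT$. Its \emph{terminal nodes} are the root and the lower ends of the legs. The total length $L$ of the legs satisfies $\E[L]=\alpha C$.

An edge of $\TT$ is \emph{main} if there is a terminal node below it, and \emph{bare} otherwise. The root edge and all edges outside $T$ are main. An edge $e\in T$ of positive length is bare with probability $e^{-\alpha w_e}$.

\paragraph{Fallback routes.}
The next lemma is core detouring with flow canceling~\cite{EGRS}. We prove it in a form that keeps the dependence on $w_e$. Let
\[
 \varphi(D)=\tfrac34+\tfrac14(2D^2+2D-3)e^{-2D}.
\]
Then $\varphi(0)=0$ and $\varphi'(D)=(2-D^2)e^{-2D}$, so $\varphi(D)\le\varphi(\sqrt2)<\kappa:=0.807$ for $D\ge0$.

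\begin{lemma}\label{lem:flow}
For each client $j$, one can route $w_j$ units of flow from $\sigma(j)$ to terminal nodes along simple paths of $\TT$, so that the total flows $\psi_e$ on the edges satisfy
\[
 \E[\psi_e]\le\varphi(\alpha w_e)/\alpha\quad\mbox{for }e\in T,\qquad\quad
 \E\Big[\sum_{e\notin T}\psi_ed_e\Big]\le C.
\]
\end{lemma}

\begin{proof}
The \emph{source} of a real number is $\sigma(j)$ if it lies in the interval of $j$, and the root if it lies in no interval. The \emph{target} of a Poisson point is the end of its leg, or the root if it has no leg. Its \emph{cell} is the set of numbers for which it is the nearest Poisson point. Send the Lebesgue measure of each cell from the respective sources to the target. Cancel opposite flows, decompose the net flow into paths from nodes with surplus to nodes with deficit, and discard the paths that start at the root. What remains routes exactly the demand of each leaf of $T$, and we share it among the clients of that leaf.

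The flow on a leg is at most the length of its cell. By translation invariance, the cells of the Poisson points in the interval of $j$ have expected total length $w_j$. This proves the second bound.

For the first bound, rescale the line so that the rate is 1. The numbers with source below $e$ form an interval $J$ of length $D=\alpha w_e$. If $J$ contains no Poisson point, the net flow on $e$ is $D$. Otherwise let $\xi$ be the sum of the distances from the two ends of $J$ to the next Poisson points inwards, and let $\xi'$ be the corresponding sum outwards. The cells of the points in $J$ have total length $D+(\xi'-\xi)/2$, so the net flow has size $|\xi'-\xi|/2$.

The variable $\xi'$ is independent of the points in $J$ and has density $ze^{-z}$. Therefore
\[
 m(z):=\E|\xi'-z|=z-2+2(2+z)e^{-z}.
\]
With probability $De^{-D}$ there is exactly one point in $J$, and then $\xi=D$. The case of two or more points gives $\xi$ the density $ze^{-z}$ on $(0,D)$. The expected size of the net flow is thus
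\[
 De^{-D}+\tfrac12De^{-D}m(D)+\tfrac12\int_0^Dze^{-z}m(z)\,dz .
\]
This vanishes at $D=0$ and has derivative $e^{-D}\big(1-D+\frac12m(D)+\frac12Dm'(D)\big)=(2-D^2)e^{-2D}$. Hence it equals $\varphi(D)$.
\end{proof}

\paragraph{From subforests to LP solutions.}
A set $Y$ of edges of $\TT$ is \emph{feasible for $\Pi$} if every tree of the forest $Y$ contains a terminal node, and merging the terminals of each such tree turns $\Pi$ into a single class. We cut feasible forests into components by a shifting argument in the style of Borchers and Du~\cite{BD}.

\begin{lemma}\label{lem:split}
There are a constant $k=k(\alpha)$ and numbers $\eta_e\ge0$, determined by $\TT$, whose sum $\eta$ satisfies $\E[\eta]\le\delta(S+C)$ and for which the following holds. If $Y$ is feasible for $\Pi$, and $O$ is a set of facilities located at nodes of $Y$, then
\[
 \LP(\Pi,U)\le\sum_{e\in Y}(d_e+\eta_e)+f(O)+\sum_{j\in U}w_j\min\{b_j,d(j,O)\}.
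\]
\end{lemma}

\begin{proof}
We first bound $\Sigma=\sum_{v}d(v,R)$, where $v$ ranges over the nodes of $\TT$. Terminal nodes and the leaf $o$ contribute nothing. Every other leaf of $T$ sends at least $\delta$ units of flow to terminal nodes, so these leaves contribute at most $\Lambda=\delta^{-1}\sum_e\psi_ed_e$. From each branching node of $T$, descend once to the left and then always to the right, down to a leaf of $T$. These paths are edge-disjoint and end in distinct leaves, so the branching nodes contribute at most $S+\Lambda$. Below a leaf of $T$ there are no more nonterminal nodes than legs, so these nodes contribute at most $L$ in total. By Lemma~\ref{lem:flow} there is an integer $\ell$, depending only on $\alpha$, with $3\,\E[\Sigma]/\ell\le\delta(S+C)$. Let $k=2^{\ell+1}$.

Choose the residue class of depths modulo $\ell$ that contributes least to $\Sigma$, and call its nodes \emph{cut nodes}. Let $\eta_e$ be the sum of $d(v,R)$ over the ends $v$ of $e$ that are cut nodes. Degrees are at most 3, so $\eta\le3\Sigma/\ell$.

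Splitting $Y$ at the cut nodes gives edge-disjoint subtrees with at most $k$ nodes each. For each such piece form a component $Q$. The set $R_Q$ consists of the terminals of the piece and, for each of its cut nodes $v$, a fixed terminal nearest to $v$. It is nonempty, because a piece without cut nodes is a whole tree of $Y$. Put each facility of $O$ into $F_Q$ for one piece that contains it. These components cost at most $\sum_{e\in Y}(d_e+\eta_e)+f(O)$.

Pieces that share a cut node share a terminal, so the sets $R_Q$ form a connected hypergraph on the classes of $\Pi$. Choose each sink $r_Q$ in a class that is closest, in this hypergraph, to the class of $o$. Set $x_Q=1$ for these components and for the free component with $R_Q=\{o\}$ and $F_Q=\emptyset$. For any $Z$, a closest class in $Z$ shares a component with a strictly closer class, and the sink of that component is outside $Z$. Thus~(\ref{eq:cut}) holds. Finally, assign each waiting client to a component that contains its nearest facility of $O$, or to the free component if $O=\emptyset$.
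\end{proof}

From now on \textsc{Round} uses this value of $k$.

\subsection{The main lemma}

Fix the Poisson points and the fallback distances. A \emph{price system} consists of numbers $B_j$, \emph{prices} $c_e\ge0$ for the edges of $\TT$, and \emph{savings} $a_{je}\ge0$ that vanish for $e\notin T$, such that
\begin{equation}\label{eq:price}
 \LP(\Pi,U)\le\val(Y,U):=\sum_{j\in U}B_j+\sum_{e\in Y}\Big(c_e-\sum_{j\in U}a_{je}\Big)
\end{equation}
for every state $(\Pi,U)$ and every $Y$ feasible for $\Pi$. Put $B=\sum_{j\in\C}B_j$ and $a_e=\sum_{j\in\C}a_{je}$.

\begin{lemma}\label{lem:main}
Fix a price system and a time $s$, and let $p=e^{-s}$. Let $K$ be the edge set of a subtree of $\TT$ that contains all main edges. Then, both for $\theta=1$ and for $\theta=\pi(p)$,
\[
 \E[\LP(\Pi_s,U_s)]\ \le\ pB+\theta\sum_{e\in K\cap T}(c_e-p\,a_e)+\pi(p)\sum_{e\notin T}c_e .
\]
\end{lemma}

\begin{proof}
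We use the random witness graph of~\cite{BGRS}, padded with loops. For each main edge that is not a leg, choose one of the main edges directly below it as its \emph{continuation}, uniformly and independently. This partitions the main edges into descending paths, each ending with a leg. The \emph{top path} starts at the root, and its witness edge joins its two ends. Any other path $P$ starts at an inner node of a path $P'$, and its witness edge joins the lower ends of $P$ and $P'$. The \emph{route} of a witness edge is the path in $\TT$ between its ends. Add $\nu$ loops at $o$, where $\nu$ is independent with $\Pr[\nu=n]=2^{-n-1}$ for $n\ge0$, and declare the top path to be their route. Identifying terminal nodes with their locations, we obtain a connected multigraph on $R$ with edge set $W$.

For a main edge $e$, let $W(e)$ be the set of witness edges whose routes contain $e$. To count them, start with the witness edge of the path of $e$ and walk upwards. At each node with two main edges directly below it, we stay on the path with probability $1/2$, and in that case gain one witness edge. If we stay on the path up to the root, the loops continue this experiment. Hence $\Pr[|W(e)|=n]=2^{-n}$ for all $n\ge1$. For a bare edge $e$, put $W(e)=W(e')$, where $e'$ is the lowest main edge above $e$. For every edge, over the choice of $W$ and of $W[p]$,
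\begin{equation}\label{eq:pi}
 \Pr\big[W(e)\cap W[p]\ne\emptyset\big]=1-\sum_{n\ge1}2^{-n}(1-p)^n=\pi(p).
\end{equation}

Given $W$, take the chain of Lemma~\ref{lem:witness}. The distribution of $(\Pi_s,U_s)$ does not depend on $W$, so we may average our bounds over $W$. Let $N(A)$ be the union of the routes of the edges in $A$. If $Y\supseteq N(A_s)$ and every tree of $Y$ contains a terminal node, then $Y$ is feasible for $\Pi_s$.

\medskip\noindent{\bf Case 1: $\theta=1$.}
Let $h(A,U)=\val((K\cap T)\cup N(A),U)$. The tree $K\cap T$ contains the root, and routes end in terminal nodes. So $\LP(\Pi_s,U_s)\le h(A_s,U_s)$. The function $h$ is the sum of a constant, a linear function of $U$, and the weighted coverage function $\sum_{e\in N(A)\setminus T}c_e$. It is therefore submodular, and Lemma~\ref{lem:compare} and~(\ref{eq:pi}) give the claim.

\medskip\noindent{\bf Case 2: $\theta=\pi(p)$.}
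Call $Y\subseteq K$ \emph{closed} if it contains the continuation of each of its main edges other than legs, and the edge directly above each of its bare edges. The set $K$ is closed, and so are unions and intersections of closed sets. Following the two rules from any edge leads to a leg, so every tree of a closed set contains a terminal node. Define
\[
 h(A,U)=\min\{\val(Y,U):\ Y\mbox{ is closed and }Y\supseteq N(A)\}.
\]
Again $\LP(\Pi_s,U_s)\le h(A_s,U_s)$.

We check that $h$ is submodular. The function $\val$ is submodular in the pair $(Y,U)$, since its nonlinear terms have the form $-a_{je}\mathbf 1[e\in Y]\mathbf 1[j\in U]$ with $a_{je}\ge0$. Let $Y$ and $Y'$ attain $h(A,U)$ and $h(A',U')$. Then $Y\cup Y'\supseteq N(A\cup A')$ and $Y\cap Y'\supseteq N(A\cap A')$, so
\begin{align*}
 h(A\cup A',U\cup U')+h(A\cap A',U\cap U')
 &\le\val(Y\cup Y',U\cup U')+\val(Y\cap Y',U\cap U')\\
 &\le h(A,U)+h(A',U').
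\end{align*}

By Lemma~\ref{lem:compare}, it suffices to bound $\E[h(A,U)]$ for independent sets $A=W[p]$ and $U=\C[p]$. The set $Y=\{e\in K:W(e)\cap A\ne\emptyset\}$ is closed, contains $N(A)$, and is independent of $U$. By~(\ref{eq:pi}),
\[
 \E[h(A,U)]\le\E[\val(Y,U)]=pB+\pi(p)\sum_{e\in K}(c_e-p\,a_e).
\]
This is the claim, because the edges outside $T$ belong to $K$ and have no savings.
\end{proof}

We use the first case until time $\gamma=\ln(7/3)$ and the second case afterwards. That is, we put $\theta(s)=1$ for $s<\gamma$ and $\theta(s)=\pi(e^{-s})$ for $s\ge\gamma$. The substitution $p=e^{-s}$ gives $\int_0^\infty\pi(e^{-s})\,ds=\ln4$ and
\begin{align*}
 \rho&:=\int_0^\infty\theta(s)\,ds=\gamma+2\ln(1+e^{-\gamma})=1.56064\ldots,\\
 q&:=1-\int_0^\infty\theta(s)e^{-s}\,ds=2\ln(1+e^{-\gamma})-e^{-\gamma}=0.28477\ldots
\end{align*}
The numbers $\rho$ and $q$ play the roles that $\gamma$ and $e^{-\gamma}$ have in~\cite{BA}.

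\section{The 1.99-approximation algorithm for rent-or-buy}\label{sec:srob}

\noindent\textbf{Algorithm RB:}
\begin{enumerate}
\item Take an $\alpha$-sample $R$ with $\alpha=1/2$, and set $b_j=d(j,R)$.
\item Run \textsc{Round}.
\item Return a spanning tree of the bought network, and connect every client to the nearest point of this tree.
\end{enumerate}

\begin{theorem}\label{thm:srob}
Algorithm RB returns a solution to SROB of expected cost at most $1.99\,(S^*+C^*)$.
\end{theorem}

\begin{proof}
The tree contains $R$, so the cost is at most the total charge of \textsc{Round}. Fix the Poisson points, and let $\psi_{je}$ be the flow of client $j$ on $e$ in Lemma~\ref{lem:flow}. Set $c_e=d_e+\eta_e$. For $e\in T$ set $a_{je}=\psi_{je}d_e$. If $e$ enters a leaf $i$ of $T$, add to $a_{je}$ the sum of $\psi_{jl}d_l$ over the legs $l$ below $i$. Let
\[
 B_j=w_jd_j+\sum_{e\in\TT}\psi_{je}d_e=w_jd_j+\sum_{e\in T}a_{je}.
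\]

To verify~(\ref{eq:price}), apply Lemma~\ref{lem:split} with $O$ the set of locations of all nodes of $Y$. Let client $j$ go to $\sigma(j)$ and follow one of its flow paths until it meets a node of $Y$ or the path ends. The distance traveled is at least $\min\{b_j,d(j,O)\}$. The client traverses no edge of $Y$. Nor does it traverse a leg below a leaf whose entering edge is in $Y$. Summing over its paths, weighted by their flows, gives
\[
 w_j\min\{b_j,d(j,O)\}\le B_j-\sum_{e\in Y}a_{je}.
\]
So we have a price system.

At time $s$, let $K$ consist of all edges except the bare edges with $w_ee^{-s}<1$. It is a subtree, because $w_e$ does not decrease towards the root. All demand below a bare edge leaves through it and no flow enters, so such an edge has $a_e=w_ed_e$. Leaving it out at the stated times lowers the integrated bound of Lemma~\ref{lem:main} by at least $d_e\,g(w_e)$, where
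\[
 g(w)=\int_0^\infty\theta(s)\max\{0,1-we^{-s}\}\,ds .
\]
Now~(\ref{eq:integral}), together with $B=C+\sum_ea_e$ and $\sum_ea_e=\sum_e\psi_ed_e$, bounds the expected charge by
\[
 C+\rho S+q\sum_{e\in\TT}\psi_ed_e+L\ln4+\rho\eta-\sum_{e\ \mathrm{bare}}d_e\,g(w_e).
\]
Take the expectation over the Poisson points, and write $D_e=w_e/2$. By Lemma~\ref{lem:flow},
\begin{equation}\label{eq:srob}
 \E[\mbox{cost}]\le(1+q+\ln2)\,C+\rho\,\E[\eta]+\sum_{e\in T}d_e\Big(\rho+2q\,\varphi(D_e)-e^{-D_e}g(2D_e)\Big).
\end{equation}

We claim that
\begin{equation}\label{eq:claim}
 2q\,\varphi(D)-e^{-D}g(2D)\le\tfrac32q\qquad\mbox{for all }D\ge0.
\end{equation}
This is clear if $2D^2+2D-3\le0$. Otherwise $w=2D>1$, and $\theta(s)\ge\pi(e^{-s})$ gives
\[
 g(w)\ge\int_0^{1/w}\frac{2(1-wp)}{1+p}\,dp\ge\frac1{w+1/3}.
\]
The last step is Jensen's inequality for the density $2w(1-wp)$ on $[0,1/w]$, whose mean is $1/(3w)$. Thus~(\ref{eq:claim}) follows if $q\,G(D)\le1$, where
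\[
 G(D)=(2D^2+2D-3)\big(D+\tfrac16\big)e^{-D}.
\]
In the range considered, $G$ is $e^{-D}$ times three positive linear factors, so $\ln G$ is concave. At $D=3$ we have $G=66.5\,e^{-3}$ and $(\ln G)'=\frac{14}{21}+\frac6{19}-1=-\frac1{57}$. Hence $G(D)\le66.5\,e^{-3+3/57}<3.5$. Since $q<2/7$, this proves~(\ref{eq:claim}).

Finally, $\rho+\frac32q<1.988$ and $1+q+\ln2<1.978$. By~(\ref{eq:srob}), (\ref{eq:claim}), (\ref{eq:C}) and $\E[\eta]\le\delta(S+C)$, the expected cost is at most
\[
 (1.988+2\delta)S^*+(1.978+2\delta)(C^*+2\delta S^*)\le1.99\,(S^*+C^*).\qedhere
\]
\end{proof}

\section{Connected facility location}\label{sec:confl}

In ConFL a terminal need not be a facility, so fallback facilities must be opened. Following Grandoni and Rothvo\ss~\cite{GR}, we choose them by solving a UFL instance whose opening costs include the distance to the sample. In our case the demands of this instance are discounted, since the fallback is seldom needed.

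A \emph{$(\lambda_f,\lambda_c)$-algorithm} for UFL runs in polynomial time and returns a solution of cost at most $\lambda_fF'+\lambda_cC'$ whenever some solution has opening cost $F'$ and connection cost $C'$. We quote two such algorithms.

\begin{lemma}[\cite{JMMSV,MYZ}]\label{lem:jms}
The greedy algorithm of Jain et al.\ is a $(1.11,\,1.78)$-algorithm for metric UFL with arbitrary demands.
\end{lemma}

\begin{lemma}[Rounding 1 in~\cite{HMM}, based on~\cite{OAI}]\label{lem:hmm}
For metric UFL with equal demands, any feasible solution of the standard LP with opening cost $F'$ and connection cost $C'$ can be rounded in polynomial time to a solution of cost at most $F'+(1+2/e)C'$.
\end{lemma}

Applying Lemma~\ref{lem:hmm} to the fractional solution that minimizes this expression gives a $(1,\,1.74)$-algorithm.

In the analysis we will stop offering facilities to the LP at a time $\tau\ge\gamma$. With $v=e^{-\tau}$, let
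\[
 \rho_\tau=\int_0^\tau\theta(s)\,ds=\rho-2\ln(1+v),\qquad
 q_\tau=1-\int_0^\tau\theta(s)e^{-s}\,ds=q+2v-2\ln(1+v).
\]

\noindent\textbf{Algorithm CF$(\alpha,\tau)$:}
\begin{enumerate}
\item Take an $\alpha$-sample $R$.
\item Run a $(\lambda_f,\lambda_c)$-algorithm with opening costs $f_i+d(i,R)$ and demands $q_\tau w_j$. Open the resulting set $I$, and buy an edge from each $i\in I$ to its nearest terminal.
\item Set $b_j=d(j,I)$ and run \textsc{Round}.
\item Return all opened facilities and a spanning tree of the bought network.
\end{enumerate}

\begin{lemma}\label{lem:confl}
The expected cost of CF$(\alpha,\tau)$ is at most $\mu_FF^*+(\mu_S+2\delta)S+(\mu_C+2\delta)C$, where
\[
 \mu_F=\lambda_f+\rho_\tau,\qquad
 \mu_S=\rho+\frac{\lambda_c\,\kappa\,q_\tau}{\alpha},\qquad
 \mu_C=1+(\lambda_c-1)q_\tau+(\lambda_f+\ln4)\,\alpha .
\]
\end{lemma}

\begin{proof}
Fix the Poisson points and $I$. We apply Lemma~\ref{lem:main} with $K$ the set of all edges and $B_j=w_jb_j$.

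For $s\ge\tau$, take $c_e=d_e+\eta_e$ and no savings. This is a price system by Lemma~\ref{lem:split} with $O=\emptyset$. For $s<\tau$, make the following changes on each edge $e$ that enters a leaf $i$ of $T$: add $f_i$ to $c_e$, and set $a_{je}=w_j\max\{0,b_j-d_j\}$ for the clients with $\sigma(j)=i$. This is a price system by Lemma~\ref{lem:split} with $O$ the set of leaves whose entering edges lie in $Y$. Its savings add up to at least $B-C$. By~(\ref{eq:integral}), the expected charge of \textsc{Round} is therefore at most
\begin{equation}\label{eq:round}
 \rho_\tau F^*+\rho S+L\ln4+\rho\eta+(1-q_\tau)C+q_\tau B .
\end{equation}

The amount spent in Step 2, plus the term $q_\tau B$, is exactly the cost of $I$ in the UFL instance. We compare $I$ with the set of leaves of $T$ that have a leg. This set contains $o$, and its modified opening cost is at most $F^*+L$. Every flow path of Lemma~\ref{lem:flow} either ends at the root or leaves $T$ at one of these leaves. Hence the cost of $I$ is at most
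\begin{equation}\label{eq:ufl}
 \lambda_f(F^*+L)+\lambda_c\,q_\tau\Big(C+\sum_{e\in T}\psi_ed_e\Big).
\end{equation}
Replace $q_\tau B$ in~(\ref{eq:round}) by~(\ref{eq:ufl}), and use $\E[L]=\alpha C$, $\E[\psi_e]\le\kappa/\alpha$ and $\E[\eta]\le\delta(S+C)$.
\end{proof}

\begin{theorem}\label{thm:confl}
ConFL has a randomized 2.45-approximation algorithm. For unit demands it has a randomized 2.40-approximation algorithm.
\end{theorem}

\begin{proof}
Use Lemmas~\ref{lem:jms} and~\ref{lem:hmm}, respectively, with the parameters below. The factors of Lemma~\ref{lem:confl} are rounded up.
\begin{center}
\begin{tabular}{c|cc|ccc}
$(\lambda_f,\lambda_c)$&$\alpha$&$\tau$&$\mu_F$&$\mu_S$&$\mu_C$\\\hline
$(1.11,\,1.78)$&$0.485$&$\ln8$&$2.436$&$2.447$&$2.445$\\
$(1,\,1.74)$&$0.494$&$\ln11$&$2.387$&$2.393$&$2.396$
\end{tabular}
\end{center}
By~(\ref{eq:C}) and $S\le S^*$, the terms involving $\delta$ add less than $0.001$ to the factors on $S^*$ and $C^*$.
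\end{proof}

\section{Concluding remarks}\label{sec:concl}

We have shown that the approximation threshold of SROB lies below 2, but we have not determined it, and the gap to 1.278 remains open. Our analysis compares with an integral optimum, so it gives no bound on an integrality gap. The constant $k$ is very large, and we have made no attempt to reduce it.

For ConFL we do not reach 2. Algorithm CF pays for all fallback facilities and for their edges to the sample, even when no client ends up using them. A way to cancel these purchases during the rounding would bring its ratio closer to that of Algorithm RB.

\end{document}
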